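\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\mk}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[On linear repetitivity]{On linear repetitivity in semisimple and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every noncompact connected semisimple Lie group contains a strongly aperiodic, linearly repetitive Delone set. For $\SL_2(\R)$, this answers a question of Beckus, Hartnick and Pogorzelski. When the group is linear, the set can be chosen to be a model set with uniquely ergodic hull. We also show that every infinite hyperbolic group admits a free linearly repetitive subshift, and that in $\SL_2(\R)$ linear repetitivity does not imply the existence of an invariant measure.
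\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected Lie group, endowed with a left-invariant Riemannian metric, and let $V_r$ be the closed ball of radius $r$ around the identity. A \emph{Delone set} is a uniformly discrete and relatively dense subset $\Lambda\subset G$. Its \emph{$r$-patch} at a point $g\in G$ is the finite set $g^{-1}\Lambda\cap V_r$.

The set $\Lambda$ is {\bf linearly repetitive} if there is a constant $C$ such that, for all $r\ge 1$ and $g,g'\in G$, the $r$-patch at $g$ is also the $r$-patch at some point of $g'V_{Cr}$. This does not depend on the choice of the Riemannian metric. The \emph{hull} of $\Lambda$ is the closure of the set of its left translates in the Chabauty--Fell topology. It is a compact $G$-space, which is minimal when $\Lambda$ is linearly repetitive. We call $\Lambda$ {\bf strongly aperiodic} if $G$ acts freely on the hull, and \emph{uniquely ergodic} if the hull carries exactly one invariant probability measure.

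The same terminology applies to \emph{configurations} on a finitely generated group $\Gamma$, that is, to maps from $\Gamma$ to a finite set (see \S\ref{conf}). The hull is then a subshift.

\medskip

Let us review what is known about the existence of such objects.

\smallskip

\noindent{\bf $\bullet$ Euclidean spaces.} Lagarias and Pleasants \cite{LP} proved that linear repetitivity is the fastest recurrence possible for an aperiodic Delone set in $\R^n$, and that it implies unique ergodicity. Examples come from primitive self-similar tilings \cite{Sol}, and from cut-and-project sets satisfying a Diophantine condition \cite{HKW}.

\smallskip

\noindent{\bf $\bullet$ Nilpotent groups.} The first aperiodic examples in non-abelian Lie groups are due to Beckus, Hartnick and Pogorzelski \cite{BHP1}. They consider simply connected nilpotent Lie groups with a lattice and a one-parameter group of dilations, endowed with a homogeneous metric. Using substitutions, they obtain linearly repetitive Delone sets with trivial stabilizer, which can be made strongly aperiodic in the 2-step case. In \cite{BHP2} they extend the unique ergodicity theorem to groups of exact polynomial growth.

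\smallskip

\noindent{\bf $\bullet$ Groups of exponential growth.} Aperiodicity alone can be achieved in great generality. Every countable group admits a free subshift \cite{GJS}, and aperiodicity can be enforced by local rules in one-ended hyperbolic groups \cite{CGR} and in various semisimple groups of higher rank \cite{Moz}. These results give no linear bound on repetitivity, and the method of \cite{BHP1} does not apply, for lack of dilations. The authors of \cite{BHP1} raise the problem of finding which locally compact groups contain sets such as theirs. They single out the following question: \emph{does $\SL_2(\R)$ contain a linearly repetitive Delone set of unbounded pattern complexity?} They consider the cut-and-project method unlikely to provide one, since polytopal windows lead to exponential complexity. They also note that this method had not produced such examples in any non-abelian group.

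\bigskip

We answer the question positively, with the strongest form of aperiodicity and with no restriction on the rank or on the center.

\begin{thm}\label{main}
Every noncompact connected semisimple Lie group contains a strongly aperiodic, linearly repetitive Delone set.
\end{thm}

Such a set $\Lambda$ has unbounded pattern complexity. Indeed, if the number of $r$-patches at points of $\Lambda$ were bounded, there would be only finitely many sets $x^{-1}\Lambda$ with $x\in\Lambda$, and the stabilizer of $\Lambda$ would be infinite.

For linear groups, we also get unique ergodicity, and the examples do come from a cut-and-project scheme.

\begin{thm}\label{linear}
Every noncompact connected linear semisimple Lie group contains a strongly aperiodic, uniquely ergodic, linearly repetitive Delone set. It can be chosen to be a regular model set whose internal group is a compact $p$-adic Lie group.
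\end{thm}

This is deduced from a statement about discrete groups.

\begin{thm}\label{perfect}
Let $\Gamma$ be an infinite finitely generated subgroup of $\GL_n(\Q)$ whose Zariski closure has a perfect identity component. Then $\Gamma$ admits a strongly aperiodic, uniquely ergodic, linearly repetitive configuration with values in $\{0,1\}$.
\end{thm}

The proof of Theorem \ref{perfect} uses finite quotients. It cannot give Theorem \ref{main}, because lattices in non-linear semisimple groups need not be residually finite. Our next result does not use residual finiteness either.

\begin{thm}\label{hyp}
Every infinite Gromov-hyperbolic group admits a strongly aperiodic, linearly repetitive configuration. If the group is non-elementary, it can be chosen so that its hull has no invariant probability measure.
\end{thm}

Applying this to a cocompact lattice (see Lemma \ref{transfer}), we see that the theorem of Lagarias and Pleasants on unique ergodicity does not extend to $\SL_2(\R)$.

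\begin{cor}\label{nomeasure}
The group $\SL_2(\R)$ contains a strongly aperiodic, linearly repetitive Delone set whose hull has no invariant probability measure.
\end{cor}

Exponential complexity is no obstacle here, because a ball of radius $Cr$ has room for exponentially many patches of radius $r$. In each construction, the $r$-pattern at a point is determined by a parameter known up to precision $e^{-O(r)}$, and the parameter can be steered with this precision in $O(r)$ steps. The steering comes from a finite automaton in Section \ref{shyp}, from exponential mixing in Section \ref{sss}, and from expansion in Section \ref{sue}. These three sections are independent, and the first is elementary.

\begin{rem}
Aperiodicity is the main point. Unbounded complexity alone can be achieved in $\SL_2(\R)$ by pulling back a Sturmian sequence along a homomorphism from a surface group onto $\Z$, but the resulting set has a very large stabilizer.
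\end{rem}

\section{Preliminaries}

\subsection{Configurations}\label{conf}

Let $\Gamma$ be a group with a finite symmetric generating set $S$. We write $|x|$ for the word length and $B_r$ for the closed ball of radius $r$ around the identity. The group acts on configurations by $(\gamma\omega)(x)=\omega(\gamma^{-1}x)$, and the \emph{hull} $X_\omega$ is the closure of the orbit of $\omega$ in the product topology. The \emph{$r$-pattern} of $\omega$ at $x$ is the map $b\mapsto\omega(xb)$ on $B_r$.

We say that $\omega$ is \emph{linearly repetitive} if there is $C$ such that, for all integers $r\ge1$ and all $x,x'\in\Gamma$, the $r$-pattern at $x$ is also the $r$-pattern at some point of $x'B_{Cr}$. Strong aperiodicity and unique ergodicity refer to the action of $\Gamma$ on $X_\omega$.

\subsection{From configurations to Delone sets}

The following construction is standard; compare \cite{BHP1}.

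\begin{lem}\label{transfer}
Let $\Gamma$ be a cocompact lattice in a noncompact connected Lie group $G$. Let $\omega:\Gamma\to\{0,\dots,m\}$ be linearly repetitive and not identically zero. Then $G$ contains a linearly repetitive Delone set $\Lambda$ whose hull is isomorphic to $G\times_\Gamma X_\omega$. If $m=1$, we can take $\Lambda=\omega^{-1}(1)$.

In particular, $\Lambda$ is strongly aperiodic if $\omega$ is, and the invariant probability measures on the two hulls are in bijection.
\end{lem}
\begin{proof}
Choose $u\in G$ with $u^j\notin\Gamma$ for $1\le j\le m$. For $\eta\in X_\omega$, set
\[\Lambda_\eta=\{xu^j:\ x\in\Gamma,\ 0\le j<\eta(x)\},\]
and let $\Lambda=\Lambda_\omega$. Each $\Lambda_\eta$ lies in finitely many $\Gamma$-orbits, so it is uniformly discrete. It is relatively dense because $\omega$ is repetitive and nonzero.

The points $y\in g\Lambda_\eta$ such that $yu^{-1}\notin g\Lambda_\eta$ are the $gx$ with $\eta(x)\neq0$. Hence the set $g\Lambda_\eta$ determines the coset $g\Gamma$, and once $g$ is chosen in this coset it determines $\eta$. So $(g,\eta)\mapsto g\Lambda_\eta$ induces a continuous equivariant injection on the compact space $G\times_\Gamma X_\omega$. Its image is the hull of $\Lambda$.

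Write $G=\Gamma V_\rho$. For $x\in\Gamma$ and $c\in V_\rho$, the $r$-patch of $\Lambda$ at $xc$ is determined by $c$ and by a pattern of $\omega$ at $x$ of radius $O(r)$, because the inclusion of $\Gamma$ in $G$ is a quasi-isometry. Linear repetitivity follows.
\end{proof}

\subsection{A Sturmian sequence}

Let $\alpha=(1+\sqrt5)/2$, and for $n\in\Z$ define $\sigma(n)=\lfloor(n+1)\alpha\rfloor-\lfloor n\alpha\rfloor$. We need two classical properties of $\sigma$.

\begin{lem}\label{sturm}\
\begin{enumerate}[(i)]
\item No element of the hull of $\sigma$ is periodic on a half-line.
\item For every integer $\ell\ge1$ there is $C_\ell$ such that, for all $r\ge1$ and $n,n'\in\Z$, the $r$-pattern of $\sigma$ at $n$ is its $r$-pattern at $n'+j\ell$ for some $1\le j\le C_\ell r$.
\end{enumerate}
\end{lem}
\begin{proof}
In any element of the hull, a sum of $q$ consecutive terms differs from $q\alpha$ by at most $1$. As $\alpha$ is irrational, this gives (i).

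The points $-i\alpha$, for $-r\le i\le r+1$, cut $\R/\Z$ into half-open arcs, and the $r$-pattern at $n$ only depends on the arc containing $n\alpha$. Both $\alpha$ and $\ell\alpha$ are quadratic irrationals, hence badly approximable. So the arcs have length at least $c/r$ for some $c>0$, and any $q$ consecutive multiples of $\ell\alpha$ are $O(1/q)$-dense in $\R/\Z$. This gives (ii).
\end{proof}

\begin{cor}\label{abelian}
Every finitely generated abelian group admits a strongly aperiodic, linearly repetitive configuration.
\end{cor}
\begin{proof}
Write the group as $F\times\Z^s$ with $F$ finite, and take the configuration $(f,n_1,\dots,n_s)\mapsto(f,\sigma(n_1),\dots,\sigma(n_s))$.
\end{proof}

\section{Hyperbolic groups}\label{shyp}

We prove Theorem \ref{hyp} by writing a Sturmian sequence on the levels of a horofunction. The coding of horofunctions by subshifts goes back to Gromov and to Coornaert and Papadopoulos \cite{CoP}. Shortlex data and aperiodic sequences indexed by horospheres are also used in \cite{CGR}, to construct subshifts of finite type.

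\subsection{Types}

Let $\Gamma$ be an infinite hyperbolic group. Order $S$, and call \emph{normal form} of $x\in\Gamma$ the lexicographically first geodesic word representing $x$. The shortlex order $\prec$ on $\Gamma$ compares elements first by length, and then by normal form.

Since triangles are thin, there is an integer $\delta\ge1$ such that:
\begin{itemize}
\item[$(*)$] two geodesics from $1$ to $x$ and to $y$ are at distance at most $\delta$ at every time $t\le|x|-|x^{-1}y|$.
\end{itemize}
There are finitely many conjugacy classes of finite subgroups \cite[III.$\Gamma$.3.2]{BH}. So we can fix an integer $R\ge\delta$ such that every finite subgroup has a conjugate contained in $B_R$.

Let $T_r(x)$ be the pair consisting of the function $b\mapsto|xb|-|x|$ on $B_r$ and of the total order on $B_r$ obtained by pulling back $\prec$ under $b\mapsto xb$. The \emph{type} of $x$ is $\tau(x)=T_R(x)$. There are finitely many types, and for $r\ge R$, the datum $T_r(x)$ determines the $(r-R)$-pattern of $\tau$ at $x$. We say that $w$ \emph{extends} $a$ if $|aw|=|a|+|w|$. The next lemma is an ordered version of Cannon's lemma on cone types \cite{Can}.

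\begin{lem}\label{cone}
Suppose that $\tau(a)=\tau(a')$ and that $w$ extends $a$. Then $w$ extends $a'$, and $T_{|w|}(aw)=T_{|w|}(a'w)$.
\end{lem}
\begin{proof}
First assume that $w$ extends both $a$ and $a'$. Let $E$ be the set of $e\in B_\delta$ with $|ae|=|a|$, ordered by means of $e\mapsto ae$. This ordered set is the same for $a$ and $a'$. Let $b\in B_{|w|}$. By $(*)$, applied to a geodesic from $1$ to $aw$ through $a$, every geodesic from $1$ to $awb$ passes through $aE$ at time $|a|$. Therefore
\[|awb|=|a|+\min_{e\in E}|e^{-1}wb|.\]
Moreover, if $e$ is the first element of $E$ achieving the minimum, the normal form of $awb$ is that of $ae$ followed by that of $e^{-1}wb$. Thus the elements $awb$ are compared first by the value of the minimum, then by $e$, and then by the normal form of $e^{-1}wb$. The same description holds for $a'$, so $T_{|w|}(aw)=T_{|w|}(a'w)$.

We now prove by induction on $|w|$ that $w$ extends $a'$. For $|w|\le1$, this is read on the type. Otherwise write $w=w_1s$ with $s\in S$ and $|w_1|=|w|-1\ge1$. Then $w_1$ extends $a$, hence $a'$. By the first part, $T_1(aw_1)=T_1(a'w_1)$, so $|a'w|=|a'w_1|+1$.
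\end{proof}

\subsection{The configuration}

Let $X_\infty$ be the set of limits of sequences $x_n^{-1}\tau$ with $|x_n|\to\infty$. It is compact, nonempty and invariant. If $\eta=\lim x_n^{-1}\tau$, then for each $y$ we have $\eta(y)=\tau(x_ny)$ for large $n$. The limit
\[H_\eta(y)=\lim_n\,\bigl(|x_ny|-|x_n|\bigr)\]
exists and only depends on $\eta$, since its increments along edges are read on $\eta$. It is a $1$-Lipschitz function $\Gamma\to\Z$. We say that $w$ is \emph{ascending at} $y$ if $H_\eta(yw)=H_\eta(y)+|w|$. The following two properties hold, the second by Lemma~\ref{cone}.

\begin{itemize}
\item[(A)] For all $x\in\Gamma$ and all integers $t\ge0$, we can write $x=aw$ with $|w|=t$ and $w$ ascending at $a$.
\item[(B)] Suppose that $\eta(y)=\eta(y')$, that $w$ is ascending at $y$, and that $|w|\ge R$. Then $w$ is ascending at $y'$, and $\eta$ has the same $(|w|-R)$-pattern at $yw$ and at $y'w$.
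\end{itemize}

Fix $\eta$ in a minimal closed invariant subset of $X_\infty$, write $H=H_\eta$, and define
\[\omega(x)=\bigl(\eta(x),\,\sigma(H(x))\bigr).\]

\begin{lem}\label{hypLR}
The configuration $\omega$ is linearly repetitive.
\end{lem}
\begin{proof}
By minimality, there is an integer $\rho$ such that $\eta$ takes all its values on every ball of radius $\rho$. Apply the pigeonhole principle along a long ascending geodesic, given by (A). We obtain $y_0\in\Gamma$ and an element $v$, ascending at $y_0$, with $\eta(y_0v)=\eta(y_0)$ and of length $\ell\ge R+\rho$.

Let $x,x'\in\Gamma$ and $r\ge1$. Write $x=aw$ with $w$ ascending at $a$ and $|w|=r+R$. Choose $b\in B_\rho$ with $\eta(y_0vb)=\eta(a)$, and $y\in x'B_\rho$ with $\eta(y)=\eta(y_0)$.

By (B) and induction on $j\ge1$, the $\rho$-pattern of $\eta$ at $yv^j$ is the same as at $y_0v$, and $H(yv^j)=H(y)+j\ell$. In particular $\eta(yv^jb)=\eta(a)$, and $H(yv^jb)-H(yv^j)$ does not depend on $j$. Set $z_j=yv^jbw$. By (B) again, $\eta$ has the same $r$-pattern at $z_j$ as at $x$, and $H(z_j)=n'+j\ell$ for some $n'$ independent of $j$.

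By Lemma \ref{sturm}, there is $j\le C_\ell r$ such that $\sigma$ has the same $r$-pattern at $H(z_j)$ as at $H(x)$. For $c\in B_r$, the integers $H(z_jc)-H(z_j)$ and $H(xc)-H(x)$ are equal, and are at most $r$ in absolute value. So $\omega$ has the same $r$-pattern at $z_j$ as at $x$. Finally, the distance from $x'$ to $z_j$ is at most $2\rho+\ell C_\ell r+r+R$.
\end{proof}

\begin{lem}\label{hypfree}
The configuration $\omega$ is strongly aperiodic.
\end{lem}
\begin{proof}
Any element of $X_\omega$ has the form $(\eta',\sigma'\circ H')$, where $\eta'=\lim x_n^{-1}\tau$ is in $X_\infty$, $H'=H_{\eta'}$, and $\sigma'$ is in the hull of $\sigma$. Suppose that $\gamma$ fixes it. Since $\gamma$ fixes $\eta'$, there is $d\in\Z$ with $H'(\gamma y)=H'(y)+d$ for all $y$. By (A), $H'$ takes all nonpositive integer values, so $\sigma'(n+d)=\sigma'(n)$ for all $n\le0$. By Lemma \ref{sturm}, $d=0$.

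Let $q$ be the cardinal of $B_\delta$ and let $t=\max_{0\le i\le q}|\gamma^i|$. By (A), there is $w$ with $|w|=t$ and $H'(w)=-t$. Then $H'(\gamma^i)=0$ and $H'(\gamma^iw)=-t$. So for large $n$ and $0\le i\le q$, the point $x_n\gamma^iw$ lies on a geodesic from $1$ to $x_n\gamma^i$, at time $|x_n|-t$. By $(*)$, the $q+1$ elements $w^{-1}\gamma^iw$ belong to $B_\delta$. Hence $\gamma$ has finite order.

Choose $y$ such that $F=y^{-1}\langle\gamma\rangle y$ is contained in $B_R$. For large $n$, all elements of the finite coset $x_nyF=x_n\langle\gamma\rangle y$ have the same type, namely $\eta'(y)$. But the type of an element $z$ tells whether $z$ is the $\prec$-first element of $zF$, and exactly one element of the coset has this property. So $F$ is trivial and $\gamma=1$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{hyp}]
Only the last assertion remains. Let $\eta'=\lim x_n^{-1}\tau$ and $\eta''=\lim y_n^{-1}\tau$ be elements of $X_\infty$ that agree on $B_t$. By (A), there is $w$ of length $t$ at which both $H_{\eta'}$ and $H_{\eta''}$ equal $-t$. For large $n$ and $n'$, this point lies on a geodesic from $1$ to $x_n^{-1}$ and on a geodesic from $1$ to $y_{n'}^{-1}$, so the Gromov product of $x_n^{-1}$ and $y_{n'}^{-1}$ is at least $t$. It follows that $\eta'\mapsto\lim x_n^{-1}$ is a well-defined continuous equivariant map $X_\infty\to\partial\Gamma$. If $\Gamma$ is non-elementary, $\partial\Gamma$ has no invariant probability measure, and therefore neither has $X_\omega$.
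\end{proof}

\section{Semisimple Lie groups}\label{sss}

We now prove Theorem \ref{main}. The horofunction is replaced by a height with values in an abelian group, built from the Iwasawa decomposition. Lemma \ref{cone} is replaced by a Diophantine estimate, in the spirit of the criterion of \cite{HKW}.

\subsection{Setting}\label{setting}

The connected subgroup corresponding to the sum of the noncompact simple ideals is closed and cocompact. By Lemma \ref{transfer}, it is thus enough to assume that $G$ has no compact factor, and to construct a strongly aperiodic, linearly repetitive configuration on one cocompact lattice.

Let $\g$ be the Lie algebra of $G$. The center $Z$ of $G$ is discrete and finitely generated, and $\bar G=G/Z=\Ad(G)$ is a product of simple groups. Let $k$ be the field of real algebraic numbers. By Borel \cite{Bor}, each simple factor contains a torsion-free cocompact lattice which is arithmetic with respect to a form of its Lie algebra over a real number field. Let $\bar\Gamma$ be the product of these lattices, and let $\Gamma$ be its inverse image in $G$. We fix a basis of $\g$ in which the structure constants, and the entries of the elements of $\bar\Gamma$, belong to $k$. This basis defines Euclidean norms on the exterior powers of $\g$.

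Since $k$ is real closed, there is an Iwasawa decomposition $G=KAN$ whose Lie algebras and restricted root spaces are defined over $k$. Recall that $Z\subset K$ and that $\bar K=K/Z$ is compact. Let $P=MAN$ be the minimal parabolic subgroup, and let $P_1,\dots,P_m$ be the maximal parabolic subgroups containing it. Let $v_i\in\bigwedge\g$ be a vector defined over $k$ which spans the top exterior power of the Lie algebra of the unipotent radical of $P_i$. The stabilizer of the line $\R v_i$ is $P_i$, and $\bigcap P_i=P$. Set
\[\beta_i(g)=\log_2\|gv_i\|,\qquad\beta=(\beta_1,\dots,\beta_m).\]
For $p\in MN$ and $a\in A$ we have $\beta(gpa)=\beta(g)+\chi(a)$, where $\chi:A\to\R^m$ is an isomorphism. Indeed, the coordinates of $\chi$ are positive multiples of the fundamental weights.

\subsection{The height}

Let $D=Z\cdot\chi^{-1}(\Z^m)$. It is a finitely generated abelian subgroup of $G$, and it normalizes $N$.

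Choose a semialgebraic triangulation of $\bar K$ defined over $k$, and lift each open simplex to $K$. The union $F$ of the lifts is relatively compact, and $K$ is the disjoint union of the $zF$ for $z\in Z$. Define $h:G\to D$ by
\[h(g)=z\cdot\chi^{-1}\bigl(\lfloor\beta_1(g)\rfloor,\dots,\lfloor\beta_m(g)\rfloor\bigr)\qquad\text{for }g\in zFAN.\]

\begin{lem}\label{height}\
\begin{enumerate}[(i)]
\item We have $h(gdn)=h(g)d$ for all $g\in G$, $d\in D$ and $n\in N$.
\item The set $\Omega=KA\cap h^{-1}(1)$ is relatively compact, and $g\in\Omega\,h(g)N$ for all $g\in G$.
\item If $L\subset G$ is compact, then $\{h(cg)h(g)^{-1}:c\in L,\ g\in G\}$ is finite.
\item There is a nonzero function $f$ on $G$, polynomial over $k$ in the entries of $\Ad(g)$, such that $h$ is locally constant at every $g$ satisfying $f(g)\ne0$ and $\|gv_i\|^2\ne4^j$ for all $i$ and all $j\in\Z$.
\end{enumerate}
\end{lem}
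\begin{proof}
Assertions (i) and (ii) follow from the definitions. For (iii), use (i) and (ii) to reduce to $g\in\Omega$, and note that $h$ takes finitely many values on any compact set.

For (iv), the Iwasawa projection $\bar G\to\bar K$ is open, and is semialgebraic over $k$. The inverse image of the union of the simplices of positive codimension is therefore a semialgebraic set over $k$ of dimension less than $\dim G$. So it lies in the zero set of some $f$ as stated. Outside this set, the component of $h$ in $Z$ is locally constant.
\end{proof}

\subsection{Two quantitative lemmas}

For $g\in G$, define
\[\Phi_r(g)=\bigl(h(b^{-1}g)\bigr)_{b\in B_r},\]
where $B_r$ is the ball in $\Gamma$. We first show that the level sets of $\Phi_r$ are at worst exponentially small. We use the following theorem of Basu, Pollack and Roy \cite[Theorem 4.1.2]{BPR}. \emph{Let a subset of $\R^q$ be defined by finitely many strict polynomial inequalities of degree at most $d$, with integer coefficients of bit length at most $\lambda$. Then each of its connected components contains a rational point whose numerators and denominators have bit length at most $\lambda d^{O(q)}$.}

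\begin{lem}\label{cells}
There are a compact set $L\subset G$ and a constant $C$ with the following property. If $r\ge1$ and $\Phi_r$ is constant near some $u\in\Omega$, then there is $u'\in L$ such that $\Phi_r$ is equal to $\Phi_r(u)$ on $u'V_\eps$, where $\eps=e^{-Cr}$.
\end{lem}
\begin{proof}
As $\g$ has no compact ideal, it is generated by finitely many restricted root vectors defined over $k$. Some product of the corresponding one-parameter subgroups is therefore a submersion at some point. Since $G$ is connected, taking a longer product we obtain a map
\[\phi:\R^q\to G,\qquad\phi(t)=\exp(t_1X_1)\cdots\exp(t_qX_q),\]
and an open cube $Q$ with integer vertices such that $\phi(Q)$ contains a neighbourhood of the closure of $\Omega$. The $X_j$ are ad-nilpotent, so $\Ad\circ\phi$ is polynomial over $k$. Let $L=\phi(\overline Q)$.

Choose $C_0$ such that $|\beta_i(b^{-1}g)|<C_0r$ for all $r\ge1$, $b\in B_r$ and $g\in LV_1$. Let $\mathcal F_r$ be the finite family of functions
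\[g\mapsto f(b^{-1}g),\qquad g\mapsto\|b^{-1}gv_i\|^2-4^j,\]
where $b\in B_r$, $1\le i\le m$ and $|j|\le C_0r$. By Lemma \ref{height}(iv), $\Phi_r$ is locally constant at every point of $LV_1$ where no member of $\mathcal F_r$ vanishes.

Each $\psi\in\mathcal F_r$ is a nonzero analytic function, so $\psi\circ\phi$ is a nonzero polynomial. Its degree is bounded independently of $r$. Since $\Gamma$ is finitely generated, its coefficients lie in a number field $E$ independent of $r$. After multiplication by a positive integer at most $e^{O(r)}$, they become algebraic integers all of whose conjugates have modulus at most $e^{O(r)}$. Taking the norm from $E$ to $\Q$, we obtain a nonzero integer polynomial $\psi^\sharp$ of bounded degree, with coefficients of bit length $O(r)$, which vanishes wherever $\psi\circ\phi$ does.

Let $U$ be an open neighbourhood of $u$ on which $\Phi_r$ is constant. The open set $Q\cap\phi^{-1}(U)$ is nonempty, so it contains a point $t_0$ at which no $\psi^\sharp$ vanishes. Consider the set of points of $Q$ at which every $\psi^\sharp$ has the same sign as at $t_0$, and let $W$ be the connected component of $t_0$ in this set. The function $\Phi_r\circ\phi$ is locally constant on $W$, hence equal to $\Phi_r(u)$ there. By the theorem quoted above, $W$ contains a rational point $t_1$ of bit length $O(r)$. Set $u'=\phi(t_1)$.

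For $\psi\in\mathcal F_r$, the number $\psi(u')$ is a nonzero element of $E$ of logarithmic height $O(r)$. By Liouville's inequality, $|\psi(u')|\ge e^{-O(r)}$. The gradient of $\psi$ on $LV_1$ is at most $e^{O(r)}$. So for a suitable $C$, no member of $\mathcal F_r$ vanishes on the connected set $u'V_\eps$, and $\Phi_r$ is constant on this set.
\end{proof}

The second lemma says that the orbits of $\Gamma$ in $G/N$ become dense exponentially fast. Its proof is Margulis' thickening argument. We write $|g|_G$ for the Riemannian distance from $1$ to $g$.

\begin{lem}\label{dense}
There is $C$ such that, for all $g,g'\in G$ and $0<\eps\le1$, some $\gamma\in\Gamma$ satisfies
\[\gamma g\in g'V_\eps N\qquad\text{and}\qquad|\gamma|\le C\bigl(1+|g|_G+|g'|_G+\log(1/\eps)\bigr).\]
\end{lem}
\begin{proof}
Let $a_t=\exp(tY)$, with $Y$ in the open negative Weyl chamber. The compact manifold $\Gamma\backslash G=\bar\Gamma\backslash\bar G$ is a product of compact quotients of simple groups. On each of them the flow $a_t$ is exponentially mixing \cite[\S 2.4]{KM}: there are $C_1,\kappa,l>0$ such that
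\[\Bigl|\int\varphi_1(xa_t)\varphi_2(x)\,dx-\int\varphi_1\int\varphi_2\Bigr|\le C_1e^{-\kappa t}\|\varphi_1\|_{C^l}\|\varphi_2\|_{C^l}\]
for all $t\ge0$ and all smooth $\varphi_1,\varphi_2$. Apply this to bump functions in each factor. For small $\eps'$, we obtain $t=O(\log(1/\eps'))$ such that $xV_{\eps'}a_t$ meets $x'V_{\eps'}$ for all $x,x'\in\Gamma\backslash G$.

Take $x=\Gamma ga_{-t}$ and $x'=\Gamma g'$. We get $\gamma\in\Gamma$ and $c\in V_{\eps'}$ with
\begin{equation}\label{meet}\gamma g\,a_{-t}ca_t\in g'V_{\eps'}.\end{equation}
Write $c=n\exp(X)$, where $n\in N$, and $X$ lies in the parabolic subalgebra opposite to that of $P$ and has norm $O(\eps')$. The operators $\Ad(a_{-t})$, for $t\ge0$, are uniformly bounded on this subalgebra, and $a_t$ normalizes $N$. Hence $\gamma g\in g'V_{O(\eps')}N$. We take for $\eps'$ a small fixed multiple of $\eps$. Finally, \eqref{meet} gives $|\gamma|_G\le|g|_G+|g'|_G+O(1+t)$, and $\Gamma$ is quasi-isometric to $G$.
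\end{proof}

\subsection{The configuration}

By Lemma \ref{height}(iv), we can fix $e\in G$ such that $h$ is locally constant at every point of $\Gamma e$: it is enough to avoid countably many proper analytic subsets. Define
\[H:\Gamma\to D,\qquad H(x)=h(x^{-1}e).\]
Fix a word metric on $D$. By Lemma \ref{height}(iii), $H$ is Lipschitz. By the same lemma, we can fix an integer $R$ such that the elements $h(c)$ and $h(cg)h(g)^{-1}$, for $c\in V_1$ and $g\in G$, all have length at most $R/2$.

Let $\sigma_D$ be a strongly aperiodic, linearly repetitive configuration on $D$ (Corollary \ref{abelian}). We define $\omega(x)$ as the pair consisting of
\begin{itemize}
\item the family of increments $\bigl(H(xs)H(x)^{-1}\bigr)_{s\in S}$;
\item the $R$-pattern of $\sigma_D$ at $H(x)$.
\end{itemize}
This takes finitely many values. Theorem \ref{main} follows from the next two lemmas.

\begin{lem}\label{ssLR}
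The configuration $\omega$ is linearly repetitive.
\end{lem}
\begin{proof}
If $x^{-1}e\in udN$ with $u\in G$, $h(u)=1$ and $d\in D$, then
\[H(xb)=h(b^{-1}u)\,d\qquad\text{for all }b\in\Gamma.\]
As $H$ is Lipschitz, there is a constant $C_1$ such that the $r$-pattern of $\omega$ at $x$ is determined by $\Phi_{r+1}(u)$ and by the $C_1r$-pattern of $\sigma_D$ at $d$.

Let $x,x'\in\Gamma$ and $r\ge1$. Write $x^{-1}e\in udN$ and $x'^{-1}e\in u_1d_1N$, with $u,u_1\in\Omega$ and $d,d_1\in D$. By the choice of $e$ and Lemma \ref{height}(i), $\Phi_{r+1}$ is constant near $u$. Lemma \ref{cells} provides $u'\in L$ and $\eps\ge e^{-O(r)}$ such that $\Phi_{r+1}=\Phi_{r+1}(u)$ on $u'V_\eps$. Since $\sigma_D$ is linearly repetitive, there is $d_2\in D$ of length $O(r)$ such that $\sigma_D$ has the same $C_1r$-pattern at $d_1d_2$ as at $d$. Note that $|d_2|_G=O(r)$.

By Lemma \ref{dense}, there are $\gamma\in\Gamma$ of length $O(r)$ and $u''\in u'V_\eps$ such that $\gamma u_1d_2^{-1}\in u''N$. Set $x''=x'\gamma^{-1}$. As $D$ normalizes $N$, we get
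\[x''^{-1}e\in\gamma u_1d_1N=u''d_1d_2N.\]
We have $\Phi_{r+1}(u'')=\Phi_{r+1}(u)$, and in particular $h(u'')=1$. Therefore $\omega$ has the same $r$-pattern at $x''$ as at $x$.
\end{proof}

\begin{lem}\label{ssfree}
The configuration $\omega$ is strongly aperiodic.
\end{lem}
\begin{proof}
Let $\omega'=\lim x_j^{-1}\omega$, and write $x_j^{-1}e\in u_jd_jN$ with $u_j\in\Omega$ and $d_j\in D$. After extracting, $u_j$ converges to some $u\in G$, and $d_j^{-1}\sigma_D$ converges to some $\sigma'$. The limit $H'(x)=\lim_jh(x^{-1}u_j)$ exists for every $x\in\Gamma$, and $\omega'$ is built from $H'$ and $\sigma'$ as $\omega$ is from $H$ and $\sigma_D$. By Lemma \ref{height}(i),
\begin{equation}\label{central}H'(zx)=z^{-1}H'(x)\qquad(z\in Z,\ x\in\Gamma).\end{equation}

For fixed $x$ and large $j$ we have $x^{-1}u_j\in V_1x^{-1}u$. So $H'(x)$ is at distance at most $R/2$ from $h(x^{-1}u)$. Given $d_0\in D$, Lemma \ref{dense} provides $x\in\Gamma$ with $x^{-1}ud_0^{-1}\in V_1N$, and then $h(x^{-1}u)$ is at distance at most $R/2$ from $d_0$. Thus the balls of radius $R$ around the points $H'(x)$ cover $D$.

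Suppose that $\gamma$ fixes $\omega'$. Since it preserves the increments of $H'$, there is $d\in D$ with $H'(\gamma x)=H'(x)d$ for all $x$. Since it preserves the second component of $\omega'$, the covering property shows that $d$ fixes $\sigma'$. Hence $d=1$, that is,
\begin{equation}\label{invH}H'(\gamma x)=H'(x)\qquad(x\in\Gamma).\end{equation}

Consequently $\beta(x^{-1}\gamma^nu)-\beta(x^{-1}u)$ is bounded, uniformly in $x\in\Gamma$ and $n\in\Z$. As $\Gamma$ is cocompact, the same holds for $x\in G$. Setting $p=u^{-1}\gamma u$, we obtain a constant $C$ such that
\begin{equation}\label{comp}\|gp^nv_i\|\le C\|gv_i\|\qquad(g\in G,\ n\in\Z,\ 1\le i\le m).\end{equation}
Let $Y_i$ be an element of the Lie algebra of $A$ whose positive eigenspaces in $\g$ add up to the Lie algebra of the unipotent radical of $P_i$. In the exterior power containing $v_i$, the eigenspace of $Y_i$ for the largest eigenvalue is exactly $\R v_i$. Taking $n=1$ and $g=\exp(-tY_i)$ with $t\to+\infty$ in \eqref{comp}, we see that $pv_i\in\R v_i$. Taking $g=1$ and $n\to\pm\infty$, we then get $pv_i=\pm v_i$. This holds for all $i$, so $p\in MN$.

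It follows that all eigenvalues of $\Ad(\gamma)$ have modulus $1$. The elements of a cocompact lattice of $\bar G$ have closed conjugacy classes, and hence are semisimple (see \cite{Rag}). So $\Ad(\gamma)$ generates a bounded subgroup of the discrete torsion-free group $\bar\Gamma$. Therefore $\gamma\in Z$, and comparing \eqref{central} with \eqref{invH} gives $\gamma=1$.
\end{proof}

\section{Uniquely ergodic examples}\label{sue}

\subsection{A criterion on finite quotients}

The configuration below is the analogue of the period-doubling sequence. Toeplitz configurations on residually finite groups are studied in \cite{CP}, and the description of such sequences as model sets with $p$-adic internal group goes back to \cite{BMS}. What we add is a condition ensuring linear repetitivity.

\begin{prop}\label{toeplitz}
Let $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ be a strictly decreasing sequence of finite index normal subgroups of a finitely generated group, with trivial intersection. Let $s_k$ be the smallest length of a nontrivial element of $\Gamma_k$, and let $\Delta_k$ be the diameter of $\Gamma/\Gamma_k$. Suppose that $\Delta_{k+3}\le Cs_k$ for some $C$ and all $k$. Then $\Gamma$ admits a strongly aperiodic, uniquely ergodic, linearly repetitive configuration with values in $\{0,1\}$.
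\end{prop}
\begin{proof}
Let $\hat\Gamma=\varprojlim\Gamma/\Gamma_k$, and let $\hat\Gamma_k$ be the closure of $\Gamma_k$ in it. The \emph{depth} $\nu(\zeta)$ of $\zeta\in\hat\Gamma\smallsetminus\{1\}$ is the largest $k$ such that $\zeta\in\hat\Gamma_k$. As $\hat\Gamma$ is uncountable, we can fix $\xi\in\hat\Gamma\smallsetminus\Gamma$. Define
\[\omega(x)=\nu(\xi x)\bmod2.\]

Let $x,x'\in\Gamma$ and $r\ge1$. Let $k$ be minimal with $s_k>2r$. Then $k\ge1$ and $\Delta_{k+2}\le Cs_{k-1}\le2Cr$. There is at most one $b\in B_r$ such that $\xi xb\in\hat\Gamma_k$. For every other $b$, the value $\omega(xb)$ only depends on the class of $x$ modulo $\Gamma_k$. If there is no exceptional $b$, any $x''$ congruent to $x$ modulo $\Gamma_k$ has the same $r$-pattern as $x$. If there is one, let $j\in\{k,k+1\}$ have parity $\omega(xb)$. Any $x''$ such that $\xi x''b$ has depth $j$ is congruent to $x$ modulo $\Gamma_k$, and has the same $r$-pattern as $x$. In both cases, the suitable $x''$ include a whole coset of $\Gamma_{k+2}$, so one of them lies within distance $2Cr$ of $x'$. Thus $\omega$ is linearly repetitive.

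By compactness, for every $\omega'\in X_\omega$ there is $\xi'\in\hat\Gamma$ such that
\begin{equation}\label{param}\omega'(x)=\nu(\xi'x)\bmod 2\qquad\text{whenever }\xi'x\ne1.\end{equation}
This $\xi'$ is unique. Indeed, let $\zeta\ne1$ have depth $j$. By density there is $x\in\Gamma$ such that $\xi'x$ has depth $j+1$. Then $\zeta\xi'x$ has depth $j$, so $\zeta\xi'$ does not satisfy \eqref{param}.

We thus obtain a map $\pi:X_\omega\to\hat\Gamma$, which is continuous because its graph is closed. It satisfies $\pi(\gamma\omega')=\pi(\omega')\gamma^{-1}$, so it is onto, and $\Gamma$ acts freely on $X_\omega$. Moreover $\pi$ is one-to-one over $\hat\Gamma\smallsetminus\Gamma$. The only $\Gamma$-invariant probability measure on $\hat\Gamma$ is the Haar measure, for which the countable set $\Gamma$ is null. So $X_\omega$ has exactly one invariant probability measure.
\end{proof}

\subsection{Congruence subgroups}

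We use the following theorem of Salehi Golsefidy \cite{SG}. \emph{Let $\Gamma\subset\GL_n(\Z[1/q])$ be generated by a finite symmetric set $S$, and suppose that its Zariski closure has a perfect identity component. Then the Cayley graphs, with respect to $S$, of the reductions of $\Gamma$ modulo the prime powers coprime to $q$ form a family of expanders.}

\begin{proof}[Proof of Theorem \ref{perfect}]
Let $q$ be a common denominator of the entries of the generators, and let $p$ be a prime not dividing $q$. For $j\ge1$, let $\Gamma(j)$ be the kernel of reduction modulo $p^j$. The quotient $\Gamma/\Gamma(j)$ has at most $p^{jn^2}$ elements. By expansion, its diameter is at most $Cj$ for some integer $C$. In particular, as $\Gamma$ is infinite, $\Gamma(j)$ has a nontrivial element of length at most $2Cj+1$.

If $\gamma\in\Gamma(j)$ is nontrivial, then $q^{|\gamma|}(\gamma-1)$ is a nonzero integer matrix divisible by $p^j$, with entries at most $e^{O(|\gamma|)}$. So $|\gamma|\ge cj$ for some $c>0$.

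Choose an integer $\lambda\ge2$ with $c\lambda>2C+1$. Set $\Gamma_0=\Gamma$ and $\Gamma_k=\Gamma(\lambda^k)$ for $k\ge1$. By the above estimates, this sequence is strictly decreasing, $\Delta_k\le C\lambda^k$, and $s_k\ge c\lambda^k$ for $k\ge 1$. So Proposition \ref{toeplitz} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
The cocompact lattice constructed in \S\ref{setting} is now a finitely generated linear group. By Selberg's lemma it has a torsion-free subgroup of finite index, which we rename $\Gamma$. The center of a connected linear semisimple group is finite. So the adjoint representation on the noncompact ideals embeds $\Gamma$ into $\GL_d(E)$ for some number field $E$, with semisimple Zariski closure by Borel's density theorem \cite{Rag}.

Restriction of scalars embeds $\Gamma$ into $\GL_n(\Q)$, with $n=d[E:\Q]$. Over $\mathbf C$, the new Zariski closure lies in the product of the Galois conjugates of the previous one, and projects onto each of them. Its radical has trivial projections, so its identity component is semisimple. Hence Theorem \ref{perfect} and Lemma \ref{transfer} apply.

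In the notation of Proposition \ref{toeplitz}, the resulting Delone set is $\Gamma\cap\xi^{-1}W$, where $W$ consists of $1$ and of the elements of odd depth. The group $\hat\Gamma$ is a closed subgroup of $\GL_n(\Z_p)$. The diagonal copy of $\Gamma$ is a cocompact lattice in $G\times\hat\Gamma$, which projects injectively to $G$ and densely to $\hat\Gamma$. The window $\xi^{-1}W$ is compact and is the closure of its interior, and its boundary is the single point $\xi^{-1}\notin\Gamma$. So the set is a regular model set.
\end{proof}

\begin{ex}
Proposition \ref{toeplitz} also applies to some amenable groups of exponential growth. Let $\Gamma=\Z^2\rtimes_T\Z$, where $T\in\SL_2(\Z)$ has trace greater than $2$. For $k\ge1$ and $n=2^k$, let $\Gamma_k=(T^n-1)\Z^2\rtimes n\Z$. Recall that the word length of $v\in\Z^2$ in $\Gamma$ is comparable to $\log(1+\|v\|)$. Every class modulo $(T^n-1)\Z^2$ contains a vector of norm $e^{O(n)}$, so $\Delta_k=O(n)$. The quadratic form $v\mapsto\det(v,Tv)$ takes nonzero integer values on $\Z^2\smallsetminus\{0\}$, and $T^n-1$ multiplies it by the exponentially large number $\det(T^n-1)$. So $s_k\ge cn$ for some $c>0$. Therefore the 3-dimensional group SOL contains a strongly aperiodic, uniquely ergodic, linearly repetitive Delone set.
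\end{ex}

\begin{rem}
We do not know whether unique ergodicity can be achieved in every non-linear semisimple Lie group. The general problem of \cite{BHP1}, for arbitrary locally compact groups, is not settled here.
\end{rem}

\end{document}
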